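\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cV{\mathcal V}
\newcommand\oX{\overline X}
\newcommand\oK{\overline K}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
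\newtheorem{remark}[theorem]{Remark}

\title{On the cone conjecture for degenerating Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cone conjecture passes from any one fiber of a family of klt
Calabi--Yau pairs with $H^2(\cO)=0$ to the very general fiber. The
singularities and the Picard number of a minimal model may change in the
family. In particular, for Calabi--Yau manifolds of any dimension the
conjecture descends along conifold transitions and all other extremal
transitions. The proof shows that the conjecture is equivalent to the
finiteness of a single numerical invariant, and that this invariant is
semicontinuous. We also obtain a Calabi--Yau counterpart of the finiteness
theorem for small cones of lattice-polarized K3 surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

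\section{Introduction}

The cone conjecture was proposed by Morrison \cite{Mor93} and extended by
Kawamata \cite{Kaw97} and Totaro \cite{Tot10}. It predicts that a Calabi--Yau
pair has finitely many minimal models up to isomorphism, and that the nef cone
of each is rational polyhedral modulo automorphisms (Conjecture~\ref{conj}).
Calabi--Yau manifolds of different topological types are linked by
\emph{extremal transitions}, in which one contracts $X$ to a singular variety
$\oX$ and then smooths $\oX$; see \cite{Rei87}. In this paper we show that the
conjecture can be transported along these links.

More precisely, suppose that one fiber of a family of klt Calabi--Yau pairs has
$H^2(\cO)=0$ and satisfies the conjecture. We prove that the very general fiber
satisfies it too (Theorem~\ref{main}). So the conjecture passes from $X$ to a
very general smoothing of $\oX$ (Corollary~\ref{transition}). It holds for a
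very general deformation of any such pair whose minimal model is a Mori dream
space (Corollary~\ref{mds}), and for pairs with $H^2(\cO)=0$ it reduces to those
defined over $\overline\Q$ (Corollary~\ref{qbar}). No form of abundance is
assumed.

The difficulty is that the divisor classes of the general fiber span only a
subspace of those on a minimal model of the special fiber. Birational
automorphisms need not preserve this subspace, and the subspace changes when
the family is flopped. We therefore do not compare the two automorphism groups.
We introduce instead the \emph{Minkowski constant} of a pair
(Definition~\ref{def:mu}). It is finite exactly when the conjecture holds
(Theorem~\ref{criterion}), and it does not increase under generization.

Our starting point is the work of Alexeev and Engel \cite{AE25}. They show that
the universal family of lattice-polarized K3 surfaces depends on a ``small
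cone'' inside the generic ample cone, and that the small cones form finitely
many orbits. In the same way, each polarization on the general fiber of a
Calabi--Yau degeneration selects its own limit, and our proof works on that
limit. The resulting cones again form finitely many orbits, provided that the
special fiber satisfies the conjecture (Theorem~\ref{small}).

The closest earlier result is due to Lutz \cite{Lut24}. Building on Wilson's
work \cite{Wil92}, she proved that the conjecture for the nef cone is invariant
under \emph{smooth} deformations of Calabi--Yau \emph{threefolds}. Li and Zhao
\cite{LZ22} studied the passage from the geometric generic fiber to the total
space. Our main tools are the minimal model program \cite{BCHM10}, Looijenga's
reduction theory \cite{Loo14}, and a finiteness argument with periods that goes
back to Szendr\H{o}i \cite{Sze99}; see Remark~\ref{rem:credit}.

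We do not prove the cone conjecture itself, and the main theorem makes no claim
about the other special fibers. The ground field is $\C$, and all pairs have
dimension $n\ge2$.

\section{Minimal vs singular models}

We first fix the form of the conjecture. For singularities of pairs we follow
\cite{KM98}.

\begin{definition}
A \emph{Calabi--Yau pair} is a projective klt pair $(X,\Delta)$, with $\Delta$ an
effective $\Q$-divisor, such that $K_X+\Delta\sim_\Q0$.
\end{definition}

Let $r$ be the least positive integer with $r(K_X+\Delta)\sim0$. There is a
rational $r$-canonical form $\omega$, unique up to a scalar, with
$\dv_X(\omega)=-r\Delta$. The discrepancy of a divisor $E$ over $X$ equals
$\ord_E(\omega)/r$.

\begin{definition}
A \emph{model} of $(X,\Delta)$ is a Calabi--Yau pair $(Y,\Delta_Y)$ admitting a
birational map to $X$ for which $\dv_Y(\omega)=-r\Delta_Y$. It is \emph{minimal}
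if $Y$ is $\Q$-factorial and every exceptional divisor over $Y$ has positive
discrepancy. An \emph{isomorphism} of models is an isomorphism of pairs; it need
not commute with the maps to $X$.
\end{definition}

Only finitely many exceptional divisors have discrepancy $\le0$
\cite[Prop.~2.36]{KM98}. Extracting them \cite[Cor.~1.4.3]{BCHM10}, we see that
every model receives a crepant birational morphism from a minimal one. Any two
minimal models are isomorphic in codimension one. All models have rational
singularities, so the numbers $h^i(Y,\cO_Y)$ do not depend on the model.

Let $N^1(Y)$ be the real vector space of $\R$-Cartier divisors modulo numerical
equivalence. A class is \emph{integral} if it is the class of a line bundle. For
an open convex cone $C$ in a real vector space with a lattice, let $C^+$ be the
convex hull of the rational points of $\overline C$. We put
$\Nef^+(Y)=\Amp(Y)^+$.

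\begin{conjecture}[Cone conjecture for $(X,\Delta)$]\label{conj}
There are finitely many minimal models $(Y,\Delta_Y)$ up to isomorphism. For
each of them, the action of $\Aut(Y,\Delta_Y)$ on $\Nef^+(Y)$ has a rational
polyhedral fundamental domain.
\end{conjecture}

The statement is unchanged if $(X,\Delta)$ is replaced by any of its models.

\begin{theorem}[{\cite[Prop.-Def.~4.1, Appl.~4.14]{Loo14}}]\label{looijenga}
Let $L$ be a lattice, let $C\subset L\otimes\R$ be an open convex cone whose
closure contains no line, and let $\Gamma\subset GL(L)$ be a subgroup preserving
$C$. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ has a rational polyhedral fundamental domain on $C^+$.
\item There is a rational polyhedral cone $\Pi\subset C^+$ with
$\Gamma\cdot\Pi\supset C$.
\item $\Gamma$ has finitely many orbits on the extreme points of the convex hull
of $C\cap L$.
\end{enumerate}
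\end{theorem}

\begin{remark}
We use the rational hull, as Morrison does. The conjecture in
\cite{Kaw97,Tot10} uses effective nef classes. By Theorem~\ref{looijenga}, its
validity for all minimal models implies Conjecture~\ref{conj}.

Conjecture~\ref{conj} in turn implies the statement for the rational hull of the
movable cone of a minimal model. Indeed, by \cite[Cor.~1.1.5]{BCHM10} the
interior of that cone is covered by the cones $\Nef^+$ of minimal models, and an
isomorphism between two minimal models is a pseudo-automorphism. So finitely
many fundamental domains span a cone $\Pi$ as in Theorem~\ref{looijenga}(2).
\end{remark}

\section{Polarized models}

In this section we show that a pair has only finitely many models carrying a
polarization of bounded degree.

\begin{definition}
A \emph{family of Calabi--Yau pairs} $(\cX,\Delta)\to T$ over a smooth connected
variety is a flat projective morphism with normal connected fibers, together
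with an effective $\Q$-divisor $\Delta$ containing no fiber, such that
$K_\cX+\Delta\sim_{\Q,T}0$ and every fiber $(X_t,\Delta_t)$ is klt.
\end{definition}

Families pull back along morphisms of smooth varieties. We need two results
from Hodge theory.

\begin{theorem}[{\cite[Thm.~1.1]{CDK95}}]\label{cdk}
Consider an integral variation of Hodge structure of weight $0$ on a smooth
variety $Z$, with polarization $Q$, and let $c\in\R$. The pairs $(z,u)$, where
$u$ is an integral Hodge class at $z$ with $Q(u,u)\le c$, form an algebraic
variety which is finite over $Z$.
\end{theorem}

Let $(\cY,\Delta)\to Z$ be a family with a relative $r$-canonical form $\omega$
whose divisor is $-r\Delta$. Normalize $\cY$ in the extension given by an $r$-th
root of $\omega$, resolve equivariantly, and shrink $Z$. This produces a smooth
projective family $\cV\to Z$, which we call the \emph{root cover}.

\begin{theorem}[{\cite[Thms.~2.2, 3.3]{Amb05}}]\label{ambro}
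Suppose that the subbundle with fibers $H^{n,0}(V_z)\subset H^n(V_z,\C)$ is flat
for the Gauss--Manin connection. Then there is a dominant, generically finite
morphism $Z'\to Z$ over which $(\cY,\Delta)$ becomes a product.
\end{theorem}

Ambro's formulation is that, after such a base change, the family is pulled back
from a base on which the moduli part of the canonical bundle formula is big. The
moduli part is the canonical extension of an eigenline in $H^{n,0}$
\cite[Lem.~5.2]{Amb04}. Under our hypothesis it is numerically trivial, so that
base is a point.

\begin{theorem}\label{finite}
Let $(X,\Delta)$ be a Calabi--Yau pair and let $v>0$. Up to isomorphism there are
only finitely many triples $(Y,\Delta_Y,H)$, where $(Y,\Delta_Y)$ is a model and
$H\in N^1(Y)$ is an integral ample class with $H^n\le v$.
\end{theorem}

\begin{proof}
\emph{Step 1: a bounded family.}
By \cite[Thm.~1.1]{Kol93}, a multiple of $H$ depending only on $n$ is base point
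free. By Kawamata--Viehweg vanishing and Castelnuovo--Mumford regularity,
$A=mH$ is then very ample for some $m=m(n)$. Adjunction on a general curve
section gives
\[
\Delta_Y\cdot A^{n-1}=-K_Y\cdot A^{n-1}\le(n-1)A^n+2 .
\]
The coefficients of $\Delta_Y$ lie in $\frac1r\Z$. So $Y$ and the support of
$\Delta_Y$ have bounded degree in a projective space of bounded dimension. Hence
all our triples occur as fibers of a projective family $(\cY,\Delta_\cY,\cO(1))$
over a scheme $U$ of finite type, with $\cO(1)$ restricting to $mH$. Let
$\Sigma\subset U(\C)$ be the set of points at which they occur.

Let $Z\subset U$ be a smooth irreducible locally closed subvariety in which
$\Sigma\cap Z$ is dense. By Noetherian induction on the closure of $\Sigma$, it
suffices to show that the fibers over a dense open subset of $Z$ are mutually
isomorphic triples. We shrink $Z$ freely.

\emph{Step 2: the fibers over $Z$ are Calabi--Yau pairs.}
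We may assume that $\cY\to Z$ is flat with normal connected fibers. We may also
assume that the reflexive sheaf $\cO(r(K_{\cY/Z}+\Delta_\cY))$ and its direct
image commute with restriction to fibers. This sheaf is trivial on the fibers
over $\Sigma$. So it has a section $\omega$ which generates it along one such
fiber, and hence everywhere after shrinking $Z$. On a simultaneous log
resolution the discrepancies are constant, so all fibers are klt. Let $\cV\to Z$
be the root cover.

\emph{Step 3: the Hodge bundle is flat.}
For a smooth projective $n$-fold $V$, let $M(V)\subset H^n(V,\Z)/\text{torsion}$
be the smallest saturated Hodge substructure whose complexification contains
$H^{n,0}(V)$. It lies in the primitive cohomology for every ample class, so cup
product polarizes it, up to sign. For a birational morphism $g\colon V'\to V$,
the map $g^*$ preserves cup product, is split by $g_*$, and is bijective on
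$H^{n,0}$. Thus $M(V)$ is a birational invariant, as a polarized integral Hodge
structure.

Let $M$ be this invariant for the root cover of $(X,\Delta)$, and let $P$ be the
variation on $Z$ given by the primitive degree $n$ cohomology of $\cV$. For
$z\in\Sigma\cap Z$, the variety $V_z$ is birational to the root cover of
$(X,\Delta)$. So there is an isometric embedding of Hodge structures
$u\colon M\to P_z$. All such embeddings have the same norm, as Hodge classes in
$\Hom(M,P)$. Being an isometric embedding is a locally constant condition on a
flat section. By Theorem~\ref{cdk}, the pairs $(z,u)$ with $u$ an isometric Hodge
embedding therefore form a variety finite over $Z$. Its image contains
$\Sigma\cap Z$, so one of its components dominates $Z$.

On some analytic open subset of $Z$ we thus have a flat family of Hodge
embeddings $u\colon M\to P_z$. The number $h^{n,0}(V_z)$ is constant, and on
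$\Sigma$ it equals $\dim M^{n,0}$. Hence $H^{n,0}(V_z)=u(M^{n,0})$ is flat on
this open set, and so on all of $Z$.

By Theorem~\ref{ambro}, the family of pairs is a product over a connected
variety $Z'$ dominating $Z$. The numerical class of $\cO(1)$ on the fibers of
this product is constant. This is the statement required in Step 1.
\end{proof}

\begin{remark}\label{rem:credit}
Szendr\H{o}i \cite{Sze99} used the period map to prove finiteness of polarized
models of Calabi--Yau threefolds. For $K$-trivial varieties of any dimension,
see also Serebrennikov \cite{Ser}. We claim no novelty for the idea of
Theorem~\ref{finite}. The proof is included because we need it for pairs, and
for models which are not $\Q$-factorial.
\end{remark}

\section{The Minkowski constant}

We now restate the cone conjecture without reference to any group.

\begin{definition}\label{def:mu}
A rational ample class $H\in N^1(Y)$ is \emph{short} if there is no nonzero
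integral class $D\in N^1(Y)$ for which $H+D$ and $H-D$ are both ample. The
\emph{Minkowski constant} of a Calabi--Yau pair is
\[
\mu(X,\Delta):=\sup H^n\in(0,\infty],
\]
where the supremum runs over all models $(Y,\Delta_Y)$ and all short classes $H$
on $Y$.
\end{definition}

The name refers to Minkowski's theorem: once $H^n>\mu$, the symmetric convex
body $\{D: H\pm D\text{ ample}\}$ contains a nonzero lattice point. It matters
that $Y$ is an arbitrary model and that $H$ is only required to be rational. The
limits in Section~\ref{sec:degen} need not be minimal, and the limit of a line
bundle need only be $\Q$-Cartier.

\begin{example}\label{rank1}
Suppose that $X$ is minimal of Picard number one, with integral ample generator
$A$. Then $X$ is its only model, the short classes are $aA$ with $0<a\le1$, and
$\mu=A^n$. For a smooth quintic threefold, $\mu=5$.
\end{example}

\begin{lemma}\label{extreme}
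The convex hull of the integral ample classes on $Y$ has an extreme point. Each
of its extreme points is a short integral class.
\end{lemma}

\begin{proof}
Choose a linear form which is positive on $\Nef(Y)\setminus0$. Its minimum on
the integral ample classes is attained on a finite set, and a vertex of the
convex hull of that set is an extreme point. Any extreme point $H$ is an
integral ample class. It cannot be the midpoint of two distinct such classes
$H\pm D$.
\end{proof}

\begin{theorem}\label{criterion}
For a Calabi--Yau pair $(X,\Delta)$, the following are equivalent:
\begin{enumerate}
\item Conjecture~\ref{conj} holds for $(X,\Delta)$.
\item $\mu(X,\Delta)<\infty$.
\item There are finitely many models $(Y,\Delta_Y)$ up to isomorphism, minimal or
not. For each of them, $\Aut(Y,\Delta_Y)$ has a rational polyhedral fundamental
domain on $\Nef^+(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
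Clearly (3) implies (1).

Assume (1). For each of the finitely many minimal models, fix a fundamental
domain and nonzero integral nef classes $L_1,\dots,L_s$ spanning it. Let $v$ be
the largest of the resulting numbers $(L_1+\dots+L_s)^n$. We claim that
$\mu\le v$.

Let $H$ be a rational ample class with $H^n>v$ on a model $Y$. Choose a crepant
morphism $g\colon Y'\to Y$ from a minimal model. After composing $g$ with an
automorphism of the pair $(Y',\Delta_{Y'})$, we can write
\[
g^*H=a_1L_1+\dots+a_sL_s,\qquad a_i\ge0 .
\]
The $L_i$ are nef and $H^n>v$, so some coefficient exceeds $1$, say $a_1>1$.

A curve contracted by $g$ has degree zero against $g^*H$, hence against $L_1$.
Since $g$ is birational and $K_{Y'}+\Delta_{Y'}\equiv0$, the relative base point
free theorem \cite[Thm.~3.24]{KM98} applies to a line bundle representing $L_1$.
It shows that $bL_1$ is $g$-free for every $b\gg0$. Being numerically trivial
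over $Y$, both $bL_1$ and $(b+1)L_1$ are pullbacks of line bundles. Hence
$L_1=g^*D$ for a nonzero integral class $D$ on $Y$.

Choose $0<\epsilon<1$ with $(1-\epsilon)a_1\ge1$. The pullbacks of
$(1-\epsilon)H\pm D$ are nonnegative combinations of the $L_i$, so these two
classes are nef. Adding $\epsilon H$, we find that $H\pm D$ are ample. Thus $H$
is not short, which proves (2).

Assume (2). By Lemma~\ref{extreme}, every model carries an integral ample class
of degree at most $\mu$. So there are finitely many models, by
Theorem~\ref{finite}. On a fixed model $Y$, all the extreme points in
Lemma~\ref{extreme} have degree at most $\mu$. By Theorem~\ref{finite} again,
they form finitely many orbits under $\Aut(Y,\Delta_Y)$.
Theorem~\ref{looijenga} now gives (3).
\end{proof}

\section{Degenerations}\label{sec:degen}

We begin with a family $(\cX,\Delta)\to T$ over a smooth curve, and a point
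$0\in T$ with local parameter $s$. Let $\oK$ be the algebraic closure of $\C(T)$
in the field of Puiseux series in $s$. By a \emph{base change} we mean replacing
$T$ by a neighborhood of the distinguished point in its normalization in a
finite subextension of $\oK$. This does not alter the central fiber. The field
$\oK$ is abstractly isomorphic to $\C$, so the previous sections apply over it.

\begin{definition}
Let $(Y,\Delta_Y)$ be a Calabi--Yau pair over $\oK$ with an ample $\Q$-Cartier
$\Q$-divisor $H$. A \emph{filling} for $H$ is a family of Calabi--Yau pairs
$(\cY,\Delta_\cY)$ over a base change of $T$, whose geometric generic fiber is
identified with $(Y,\Delta_Y)$, and on which $H$ extends to a relatively ample
$\Q$-Cartier divisor.
\end{definition}

The following construction is a standard use of the minimal model program;
compare \cite{KX20}. What we need from it is the description of the central
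fiber.

\begin{proposition}\label{filling}
Let $(Y,\Delta_Y)$ be any model of $(X_{\oK},\Delta_{\oK})$, and let $H$ be an
ample $\Q$-Cartier $\Q$-divisor on $Y$. Then $H$ has a filling whose central
fiber is a model of $(X_0,\Delta_0)$.
\end{proposition}

\begin{proof}
We may assume that $H$ is effective. After a base change, $Y$, $H$, and the
birational map to $X_{\oK}$ are defined over $\C(T)$. Shrinking $T$, we find a
rational $r$-canonical form $\Omega$ on $\cX$, for some $r$, with
\[
\dv_\cX(\Omega)=-r(\Delta+X_0).
\]
By inversion of adjunction \cite[Thm.~5.50]{KM98}, the pair $(\cX,\Delta+X_0)$ is
plt. That is,
\begin{equation}\label{plt}
\ord_E(\Omega)>-r\quad\text{for every divisor $E\ne X_0$ over $\cX$.}
\end{equation}

The prime divisors of $Y$ which are exceptional over the generic fiber of $\cX$
dominate $T$ and have discrepancy $\le0$ for the klt pair $(\cX,\Delta)$. By
\cite[Cor.~1.4.3]{BCHM10}, there is a $\Q$-factorial crepant model
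$(\cX',\Delta')\to(\cX,\Delta)$ extracting exactly these. Then $\Delta'\ge0$, the
fiber $X'_0$ is irreducible, and the map $\varphi$ from the generic fiber of
$\cX'$ to $Y$ is a birational contraction.

Let $p$ and $q$ be the maps from a resolution of $\varphi$ to its source and
target, and put $H'=p_*q^*H$. By the negativity lemma, $p^*H'-q^*H$ is effective.
It is $p$-exceptional, hence $q$-exceptional. So $H'$ and $H$ have the same
section ring, and $Y$ is the ample model of $H'$.

Write $H'$ also for its closure in $\cX'$. For small rational $\epsilon>0$ the
pair $(\cX',\Delta'+\epsilon H')$ is klt, and
$K_{\cX'}+\Delta'+\epsilon H'\sim_{\Q,T}\epsilon H'$ is big over $T$. By
\cite[Thm.~1.2]{BCHM10} this pair has a log canonical model
$\psi\colon\cX'\dashrightarrow\cY$ over $T$, whose generic fiber is $Y$. Put
$\Delta_\cY=\psi_*\Delta'$. Then $K_\cY+\Delta_\cY\sim_{\Q,T}0$, so $\psi_*H'$ is
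$\Q$-Cartier and relatively ample. It extends $H$.

The map $\psi$ extracts no divisors. Hence the fiber $Y_0$ is a prime divisor of
multiplicity one, and it defines the same valuation as $X_0$. We have
$\dv_\cY(\Omega)=-r(\Delta_\cY+Y_0)$, so $(\cY,\Delta_\cY+Y_0)$ is plt by
\eqref{plt}. By adjunction \cite[Thm.~5.50, Prop.~5.51]{KM98}, $Y_0$ is normal
and $(Y_0,\Delta_\cY|_{Y_0})$ is klt. Shrinking $T$, we obtain a filling.

Finally, the residue of $\Omega$ is an $r$-canonical form on the common function
field of $X_0$ and $Y_0$. Its divisors on these two varieties are $-r\Delta_0$
and $-r\Delta_\cY|_{Y_0}$. So the central fiber is a model of $(X_0,\Delta_0)$.
\end{proof}

\begin{lemma}\label{lift}
Let $\cY$ be a filling for $H$ with $H^2(Y_0,\cO_{Y_0})=0$, and let $H_0$ be the
restriction to $Y_0$ of the extension of $H$. There is an injective linear map
\[
\iota_\cY\colon N^1(Y_0)\to N^1(Y)
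\]
which preserves intersection numbers, takes integral classes to integral classes
and ample classes to ample classes, and sends $H_0$ to $H$.
\end{lemma}

\begin{proof}
The obstructions to extending a line bundle from $Y_0$ to its infinitesimal
neighborhoods lie in $H^2(Y_0,\cO_{Y_0})=0$. By Grothendieck's existence theorem,
every line bundle $D_0$ on $Y_0$ therefore extends to a line bundle $D$ on
$\widehat\cY=\cY\times_T\Spec\C[[s]]$. Let $\iota_\cY(D_0)$ be the class of $D$
on the geometric generic fiber of $\widehat\cY$. This is an integral class in
$N^1(Y)$, because the N\'eron--Severi group is unchanged by extensions of
algebraically closed fields.

Intersection numbers are constant in flat families. A class $D$ is numerically
trivial if and only if $D\cdot H^{n-1}=D^2\cdot H^{n-2}=0$
\cite[Thm.~9.6.3]{Kle05}. Hence $D$ is numerically trivial on the generic fiber
if and only if $D_0$ is numerically trivial. So $\iota_\cY$ is well defined and
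injective, and it sends $H_0$ to $H$. A line bundle on $\widehat\cY$ which is
ample on the closed fiber is ample, which gives the remaining assertion.
\end{proof}

Now let $T$ have any dimension. Choose a countable algebraically closed field
$k\subset\C$ over which the family and the point $0$ are defined. We call
$t\in T(\C)$ \emph{very general} if it lies on no proper closed subvariety
defined over $k$.

\begin{theorem}\label{main}
Let $(\cX,\Delta)\to T$ be a family of Calabi--Yau pairs, let $0\in T$ be a point
with $H^2(X_0,\cO_{X_0})=0$, and let $t\in T$ be very general. Then
\[
\mu(X_t,\Delta_t)\le\mu(X_0,\Delta_0).
\]
In particular, if the cone conjecture holds for $(X_0,\Delta_0)$, then it holds
for $(X_t,\Delta_t)$, in the strong form of Theorem~\ref{criterion}(3).
\end{theorem}

\begin{proof}
We may assume that $\dim T>0$. Choose a smooth connected curve mapping to $T$
whose image contains $0$ and $t$, and let $\oK$ be the algebraic closure of its
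function field. As $t$ is very general, the point $t$ and the generic point of
the curve define embeddings $k(T)\subset\C$ and $k(T)\subset\oK$. Both fields
are algebraically closed, of transcendence degree the continuum over $k(T)$. So
they are isomorphic over $k(T)$, and such an isomorphism identifies
$(X_t,\Delta_t)$ with $(X_{\oK},\Delta_{\oK})$. The definition of $\mu$ is
purely algebraic. It thus suffices to bound $\mu(X_{\oK},\Delta_{\oK})$ when $T$
is a curve.

Let $Y$ be a model of the geometric generic fiber, and let $H$ be a rational
ample class on $Y$ with $H^n>\mu(X_0,\Delta_0)$. Take the filling $\cY$ of
Proposition~\ref{filling}. Its central fiber $Y_0$ is a model of
$(X_0,\Delta_0)$. The rational ample class $H_0$ satisfies
$H_0^n=H^n>\mu(X_0,\Delta_0)$, so it is not short. Thus there is a nonzero
integral class $D_0$ on $Y_0$ with $H_0\pm D_0$ ample.

We have $h^2(Y_0,\cO_{Y_0})=h^2(X_0,\cO_{X_0})=0$. By Lemma~\ref{lift}, the class
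$D=\iota_\cY(D_0)$ is integral and nonzero, and $H\pm D$ are ample. So $H$ is not
short, which proves the inequality. The last statement follows from
Theorem~\ref{criterion}.
\end{proof}

\begin{corollary}\label{transition}
Let $X$ be a projective manifold with $K_X\sim0$ and $H^2(X,\cO_X)=0$, and let
$X\to\oX$ be a birational morphism to a normal projective variety. Let
$\cX\to T$ be a flat projective deformation of $\oX$ over a smooth connected
base, for instance a smoothing. If the cone conjecture holds for $X$, then it
holds for the very general fiber of $\cX\to T$.
\end{corollary}

\begin{proof}
The variety $\oX$ has rational Gorenstein singularities and $K_{\oX}\sim0$, and
$X$ is a model of it. The nearby fibers also have rational Gorenstein
singularities \cite{Elk78}. The number $h^0(\omega_{X_t})=h^n(\cO_{X_t})$ is
locally constant \cite{DJ74}, so a generator of $\omega_{\oX}$ extends to them.
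After shrinking $T$ we thus have a family of Calabi--Yau pairs with $\Delta=0$,
and Theorem~\ref{main} applies.
\end{proof}

\begin{corollary}\label{mds}
In the setting of Theorem~\ref{main}, suppose that a minimal model of
$(X_0,\Delta_0)$ is a Mori dream space. Then the cone conjecture holds for the
very general fiber.
\end{corollary}

\begin{proof}
A Mori dream space has finitely many small $\Q$-factorial modifications, and
their nef cones are rational polyhedral. By Theorem~\ref{looijenga}, the
conjecture holds for $(X_0,\Delta_0)$.
\end{proof}

\begin{corollary}\label{qbar}
Among $n$-dimensional Calabi--Yau pairs with $H^2(X,\cO_X)=0$, the cone
conjecture holds for all as soon as it holds for those which can be defined over
$\overline\Q$.
\end{corollary}

\begin{proof}
By spreading out, any such pair is a fiber of a family defined over
$k=\overline\Q$, at a point which is very general with respect to $k$. After
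shrinking the base, all fibers have $H^2(\cO)=0$. Apply Theorem~\ref{main} to any
$\overline\Q$-point $0$.
\end{proof}

\begin{remark}
The finiteness of the set of all models passes to the very general fiber by
itself, without any hypothesis on cones. Indeed, fix an ample line bundle on each
of the finitely many models of $(X_0,\Delta_0)$. By Proposition~\ref{filling} and
Lemma~\ref{lift}, every model of $(X_{\oK},\Delta_{\oK})$ then has an ample line
bundle of bounded degree, and Theorem~\ref{finite} applies.
\end{remark}

\begin{example}
The inequality in Theorem~\ref{main} fails if $H^2(\cO)\neq0$. Let $X_0$ be a
projective K3 surface of Picard number at least two. Then $\mu(X_0)<\infty$, by
Sterk's theorem \cite{Ste85} and Theorem~\ref{criterion}. But $X_0$ has primitive
polarizations of arbitrarily large degree $2d$, and a very general deformation
preserving one of them has $\mu=2d$ by Example~\ref{rank1}.
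\end{example}

\section{Small cones}

We return to a family over a pointed curve, and describe how the filling depends
on the polarization. In this section we assume that
$H^1(X_0,\cO_{X_0})=H^2(X_0,\cO_{X_0})=0$, and we fix a model $(Y,\Delta_Y)$ of
the geometric generic fiber.

\begin{lemma}\label{codim1}
Over a common base change, any two fillings $\cY,\cY'$ of $(Y,\Delta_Y)$,
possibly for different polarizations, are isomorphic in codimension one. Their
central fibers are models of $(X_0,\Delta_0)$.
\end{lemma}

\begin{proof}
Choose $r$-canonical forms $\Omega,\Omega'$ with divisors
$-r(\Delta_\cY+Y_0)$ and $-r(\Delta_{\cY'}+Y_0')$. Their ratio is a function on
the base, so we may assume that $\Omega'=s^a\Omega$. By inversion of adjunction,
\eqref{plt} holds for both fillings. Thus
$\ord_{Y_0'}(\Omega)\ge-r=\ord_{Y'_0}(\Omega')$, which gives $a\le0$. By symmetry
$a=0$. Then \eqref{plt} forces $Y_0$ and $Y_0'$ to define the same valuation,
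which proves the first claim. For the second, compare with the filling of
Proposition~\ref{filling} and take residues.
\end{proof}

\begin{definition}
The \emph{small cone} of a filling $\cY$ is
\[
\sigma(\cY):=\iota_\cY(\Amp(Y_0))\subset\Amp(Y).
\]
\end{definition}

A small cone is open in its linear span, which may be a proper subspace. So these
cones play the role of the generalized small cones of \cite{AE25}.

\begin{theorem}\label{small}
Every rational ample class on $Y$ lies in exactly one small cone. If the cone
conjecture holds for $(X_0,\Delta_0)$, then the small cones form finitely many
orbits under $\Aut(Y,\Delta_Y)$.
\end{theorem}

\begin{proof}
A rational ample class lies in the small cone of its filling. Suppose that it
lies in both $\sigma(\cY)$ and $\sigma(\cY')$. Then a multiple of it is
represented by ample line bundles on $\widehat\cY$ and on $\widehat\cY'$. By
semicontinuity $H^1(Y,\cO_Y)=0$, so after passing to a further multiple these
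bundles agree on the generic fiber. The central fibers are irreducible principal
divisors. By Lemma~\ref{codim1}, the two bundles therefore agree in codimension
one and have the same section ring. Hence $\widehat\cY\simeq\widehat\cY'$,
compatibly with the generic fibers, and $\sigma(\cY)=\sigma(\cY')$.

The group $\Aut(Y,\Delta_Y)$ permutes the small cones, by changing the
identification of the generic fiber of a filling with $Y$. By
Lemmas~\ref{extreme}, \ref{lift} and \ref{codim1}, every small cone contains an
integral class of degree at most $\mu(X_0,\Delta_0)<\infty$. These classes form
finitely many orbits by Theorem~\ref{finite}, and each of them determines its
small cone.
\end{proof}

Our argument does not give the converse of Corollary~\ref{transition}, since a
divisor class on $X$ need not come from the smoothing. Nor does it apply when the
central fiber is reducible or not klt. It would be interesting to know whether,
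for such degenerations, the cone conjecture for the general fiber follows from
the conjecture for a minimal log canonical center of the limit.

\end{document}
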